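\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Limit laws for random matching with concave costs\\ in dimensions three and four}
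\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When two samples come from the same distribution, the usual central limit theorem for their optimal transport cost degenerates. Nondegenerate limits in dimension greater than one have recently been found for the quadratic cost. This article treats the concave costs $|x-y|^p$, $0<p<1$, for two uniform samples of size $n$ on the flat torus. In dimension three, for $p>1/2$, the average cost fluctuates on the scale $n^{-(p+1)/3}$ and its limit is a weighted sum of centered chi-squared variables. This statement fails for every $p\le1/2$. In dimension four, for every $p\in(0,1)$, the scale is $n^{-(p+2)/4}\sqrt{\log n}$ and the limit is Gaussian. We also obtain the asymptotic variances. The limits depend on the cost through a single positive constant, the effective conductivity of the random network obtained by linearizing the dual problem.
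\end{abstract}

\section{Introduction}

Optimal matching is a basic way of comparing two point clouds. One pairs each point of the first cloud with a point of the second and minimizes the average cost of the pairs. If the cost is a concave power of the distance, the minimum is a metric between the two empirical measures. Calibrating it requires its distribution when both clouds are sampled from the same law.

The difficulty is that the minimum has no linear term in this situation. Its mean is determined at the scale of neighboring points, while its fluctuations in low dimensions come from imbalances between distant regions. One has to find the price of moving a small excess of mass through a matching that is far from smooth.

\subsection{Earlier results and remaining obstacles}

Let $T_n$ be the optimal average cost for two independent uniform samples of size $n$ in dimension $d$, with cost $|x-y|^p$. The study of its size goes back to \cite{AKT}. For $p<d/2$, the rescaled cost $n^{p/d}T_n$ converges to a constant \cite{BB}. Concave costs have been studied in detail on the line \cite{GT} and, in infinite volume, in \cite{HJW}.

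Much less is known about fluctuations. The central limit theorem of \cite{dBL} has zero variance when the two laws agree, and limit laws in that case are listed as an open problem in \cite[Section 7]{survey}. For $p=2$, the linearization of the Monge--Amp\`ere equation proposed in \cite{CLPS} and justified in \cite{AST} suggests comparing the cost with a squared $H^{-1}$ norm. Ledoux \cite{Led} derived a limit law for a smoothed empirical measure in this way. The closest work to ours is by Feng and Mordant \cite{FM}. They treat the unsmoothed quadratic cost between one sample and the uniform measure on the torus, and obtain chi-squared series for $d=2,3$ and a Gaussian limit for $d=4$. Feng \cite{Feng} covers $d\ge5$ for the same cost. For $p\ge2$ there are also variance bounds \cite{GKT}.

These results use the convexity of the cost. For $p<1$ there is no Monge--Amp\`ere equation to linearize around the identity, and one long edge is cheaper than a chain of short edges covering the same distance. The bounded differences inequality gives $\Var T_n=O(1/n)$. We are not aware of a published limit law for these costs in dimension three or four.

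\subsection{Outline of the results and the method}

We prove that, on the flat torus, there are constants $a=a(d,p)\in(0,\infty)$ with
\begin{align}
n^{(p+1)/3}(T_n-\E T_n)&\rightsquigarrow\frac1{4\pi^2a}\sum_{k\in\Z^3\setminus\{0\}}\frac{N_k^2-1}{|k|^2}
&&\text{if }d=3,\ \tfrac12<p<1,\label{lim3}\\
\frac{n^{(p+2)/4}}{\sqrt{\log n}}(T_n-\E T_n)&\rightsquigarrow\mathcal N\Big(0,\frac1{16\pi^2a^2}\Big)
&&\text{if }d=4,\ 0<p<1.\label{lim4}
\end{align}
Here $\rightsquigarrow$ denotes convergence in law and the $N_k$ are independent standard normal variables. The variances converge as well, and the range of $p$ in \eqref{lim3} cannot be lowered.

The proof linearizes the first-order conditions of the dual problem around the random optimum. For a finite matching these conditions are not differentiable. We therefore first show that the dual potential has exactly the law of the potential of a semi-discrete problem with exponential masses. The Jacobian of that problem is a weighted graph Laplacian. Its inverse turns out to be close, in Hilbert--Schmidt norm, to the inverse of $-a\Delta$. Two variance inequalities then show that the cost is asymptotically a quadratic form in the data.

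Several ingredients come from earlier work. The spanning tree formed by leave-one-out matchings is studied in \cite{CSS}, and a change of variables to shortest-path potentials is used for independent costs in \cite{Mor}. The semi-discrete dual problem and its Jacobian are treated in \cite{AHA,KMT}. We use the truncation method of \cite{Sta}, the homogenization framework of \cite{Koz,PV}, and the combination of variance inequalities with Green function bounds familiar from \cite{GO}. Our uniqueness argument for stationary allocations has a counterpart in \cite{HS}. We prove the versions that we need.

\section{Matching and its dual problem}

This section fixes the notation and collects the deterministic facts about the dual problem. All proofs are in the appendix.

\subsection{The setting}

We rescale to unit density. Let $L=n^{1/d}$ and $\T=\R^d/L\Z^d$, and let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform on $\T$. The optimal total cost is
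\[
\cM_n=\min_{\varsigma\in S_n}\sum_{i=1}^n\dist(X_i,Y_{\varsigma(i)})^p,\qquad\text{so that}\qquad T_n=\frac{\cM_n}{nL^p}.
\]
Throughout, $d\in\{3,4\}$, $0<p<1$, and $L$ is large. Constants $c,C$ and those implied by $\lesssim$ do not depend on $n$. We write $\av g=n^{-1}\int_\T g$, and $\|\cdot\|_2$ and $(\cdot,\cdot)$ refer to $L^2(\T)$. Functions on $\T$ are identified with periodic functions on $\R^d$.

We fix a smooth radial probability density $\eta$ supported in the unit ball and put $\tilde g=g*\eta$. For $k\in\Z^d\setminus\{0\}$, let $\varphi_k(x)$ be $\sqrt2\cos(2\pi k\cdot x/L)$ for one member of each pair $\pm k$, and $\sqrt2\sin(2\pi k\cdot x/L)$ for the other. Then $\av{\varphi_k^2}=1$ and $-\Delta\varphi_k=\lambda_k\varphi_k$, where $\lambda_k=4\pi^2|k|^2/L^2$.

\subsection{Laguerre cells and the linearized dual problem}

Let $\cY\subset\R^d$ be the set of lifts of $Y_1,\dots,Y_n$, which we call \emph{sites}. Almost surely, three sites are collinear only if they are lifts of the same point, and we assume this. For a periodic function $\psi$ on $\cY$, that is, a vector in $\R^n$, define
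\[
f_\psi(x)=\min_{y\in\cY}\{\psi_y+|x-y|^p\},\qquad V_y=\{x:\text{the minimum is attained at }y\}.
\]
The cell $V_y$ need not be connected. Its \emph{radius} is $\max_{x\in V_y}|x-y|$, which is at most $L$. Let $\varrho$ be a continuous density with $\frac12\le\varrho\le2$ and $\av\varrho=1$, and put $m_y(\psi)=\int_{V_y}\varrho$. We take $\varrho\equiv1$ unless stated otherwise.

Consider the open convex set
\[
\Omega=\{\psi:|\psi_y-\psi_z|<|y-z|^p\text{ for all }y\ne z\}.
\]
Since $t\mapsto t^p$ is strictly subadditive, some cell has at most one point if $\psi\notin\Omega$. If $\psi\in\Omega$, each site is interior to its own cell and belongs to no other. In that case $f_\psi(y)=\psi_y$, and
\begin{equation}\label{sat}
|f_\psi(x)-f_\psi(x')|\le|x-x'|^p,\qquad f_\psi(x)-f_\psi(y)=|x-y|^p\quad\text{for }x\in V_y.
\end{equation}

Let $H_{yz}(x)=|x-y|^p-|x-z|^p$, and let $\mathrm dS$ denote surface measure. Define conductances and a Laplacian by
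\[
\kappa_{yz}=\int_{V_y\cap V_z}\frac{\varrho\dd S}{|\nabla H_{yz}|},\qquad (Au)_y=\sum_{z\ne y}\kappa_{yz}(u_y-u_z).
\]
For periodic $u$ and $v$, put $\cE(u,v)=\sum_yv_y(Au)_y$, the sum being over one period, and $\cE(u)=\cE(u,u)$. A function $u$ on the sites is also regarded as the function on $\R^d$ equal to $u_y$ on $V_y$. On each face $V_y\cap V_z$ we define two measures,
\[
\mathrm d\nu=|\nabla H_{yz}|\dd S,\qquad \mathrm de_u=(u_y-u_z)^2\,\frac{\varrho\dd S}{|\nabla H_{yz}|},
\]
so that $e_u(\T)=\cE(u)$. Finally, with $N(B)$ the number of sites in $B$, let
\[
w(x)=\big(1+N(B(x,20))\big)^{(2-p)/d},\qquad W=\max w,\qquad \osc_g(x)=\min_{b\in\R}\int_{B(x,2)}(g-b)^2 .
\]

\begin{lemma}\label{geom}
Let $\psi\in\Omega$.
\begin{enumerate}
\item[(i)] The $\kappa_{yz}$ are continuous in $\psi$ and in the positions of the sites. The map $\psi\mapsto m(\psi)$ is $C^1$, with Jacobian $-A$.
\item[(ii)] For $|x'-x|\le2$ and $s\le4$, we have $\nu(B(x',s))\lesssim w(x)s^{d-2+p}$. Moreover,
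\[
|\nabla H_{yz}(x)|\gtrsim|y-z|\max(|x-y|,|x-z|)^{p-2}.
\]
\item[(iii)] For every $u$ and $x$, we have $\osc_u(x)\lesssim w(x)\,e_u(B(x,2))$.
\item[(iv)] The map $\psi\mapsto m(\psi)$ is a $C^1$ diffeomorphism from $\Omega$ modulo constants onto the simplex $\{m_j>0,\ \sum m_j=n\}$. Up to constants, $f_\psi$ is the unique maximizer of $\int f\varrho-\sum_jm_j(\psi)f(Y_j)$ among functions satisfying the inequality in \eqref{sat}.
\end{enumerate}
\end{lemma}

Parts (i)--(iii) are local. They also apply to nonperiodic configurations without collinear triples, in any bounded region that meets finitely many cells. Part (iii) gives
\begin{equation}\label{coer}
|\nabla\tilde u(x)|^2\lesssim w(x)e_u(B(x,2)),\qquad \|\nabla\tilde u\|_2^2+\|u-\tilde u\|_2^2\lesssim W\cE(u).
\end{equation}

Let $u^y$ solve $Au^y=\delta_y-m/n$ with $\av{u^y}=0$. We denote by $G$ the symmetric operator on $L^2(\T)$ with kernel $G(\cdot,x)=u^y$ for $x\in V_y$. If $\av g=0$, then $u=Gg$ solves $(Au)_y=\int_{V_y}g$.

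\section{Matching potentials via semi-discrete transport}

This section identifies the law of the dual potential of the matching. Let $\psi^*_j$ be the optimal cost of matching $X_1,\dots,X_{n-1}$ to the points $Y_i$, $i\ne j$. Minimizing over the partner of $X_n$ gives $\cM_n=f_{\psi^*}(X_n)$. Put $f^*=f_{\psi^*}-\av{f_{\psi^*}}$.

\begin{proposition}\label{dirichlet}
Fix $Y_1,\dots,Y_n$, and let $X_1,\dots,X_{n-1}$ be independent with density $\varrho/n$. Then $m(\psi^*)$ is uniformly distributed on the simplex.
\end{proposition}

This is a multivariate form of the law of uniform spacings. It leads to the following model.

\begin{definition}\label{model}
Let $g_1,\dots,g_n$ be independent standard exponential variables, independent of the $Y_j$, and let $m_j=ng_j/\sum_ig_i$. The \emph{semi-discrete potential} is $f=f_\psi$, where $m(\psi)=m$ and $\av f=0$.
\end{definition}

By Proposition \ref{dirichlet}, $(Y,f^*)$ and $(Y,f)$ have the same law. Unlike $f^*$, the potential $f$ is a differentiable function of independent variables. From now on, $V_y$, $A$ and $G$ refer to Definition \ref{model}.

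\section{Asymptotic properties of the optimal cost}

We now state the main results. Put $\alpha=(4-d)/2$. Let $\sigma^2=L$ if $d=3$ and $\sigma^2=\log L$ if $d=4$.

\begin{assumption}\label{ass}
The exponent satisfies $\alpha<p<1$.
\end{assumption}

The increments of the potential over distance $r$ are at most of order $r^\alpha$, up to small corrections. By \eqref{sat}, a cell of radius $r$ requires an increment $r^p$. Assumption \ref{ass} thus makes large cells rare. Fix $\gamma$ with $\alpha<\gamma<\min(p,3/4)$.

\begin{proposition}\label{local}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item[(a)] For every $q>0$, we have $\P(|f(x)-f(0)|>|x|^\gamma)\le C_q|x|^{-q}$ for all $x\neq0$ and all $n$.
\item[(b)] The marked sites $(y,m_y)$ and the function $f-f(0)$ converge jointly in law, locally in $\R^d$. The limit consists of a unit Poisson process $\omega$ with independent standard exponential marks, and a potential whose cells have these marks as volumes. Modulo constants, this potential is a function of $\omega$ that commutes with isometries.
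\end{enumerate}
\end{proposition}

Let $\cK=\{k\ne0:\lambda_k\le(\log L)^{-4}\}$. Given $a>0$, let $\beta_k=1/(a\lambda_k)$ for $k\in\cK$ and $\beta_k=0$ otherwise. Let $\Gamma$ be the convolution operator with $\Gamma\varphi_k=\beta_k\varphi_k$ and $\Gamma1=0$. Note that $\sum_k\beta_k^2\asymp n\sigma^2$.

\begin{proposition}\label{homog}
Let Assumption \ref{ass} hold. There is $a=a(d,p)\in(0,\infty)$ such that $\E\|G-\Gamma\|_{\mathrm{HS}}^2=o(n\sigma^2)$.
\end{proposition}

The constant $a$ is the ratio of mean current to mean gradient for stationary harmonic functions on the limiting network of Proposition \ref{local}. With this value of $a$, define
\[
Q_n=\frac1{2n}\sum_{k\in\cK}\beta_k\Big(\sum_{i=1}^n\varphi_k(X_i)-\sum_{j=1}^n\varphi_k(Y_j)\Big)^2 .
\]

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold. Then $\Var(\cM_n-Q_n)=o(n\sigma^2)$.
\end{theorem}

Theorem \ref{main} reduces the fluctuations of the cost to those of an explicit quadratic statistic. The limit laws follow from it.

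\begin{corollary}\label{laws}
\begin{enumerate}
\item[A.] If $d=3$ and $1/2<p<1$, then \eqref{lim3} holds, and
\[
n^{2(p+1)/3}\Var T_n\to\frac1{8\pi^4a^2}\sum_{k\in\Z^3\setminus\{0\}}|k|^{-4}.
\]
\item[B.] If $d=4$ and $0<p<1$, then \eqref{lim4} holds, and $n^{1+p/2}\Var T_n/\log n\to1/(16\pi^2a^2)$.
\item[C.] If $d=3$ and $0<p\le1/2$, then \eqref{lim3} fails for every $a\in(0,\infty)$.
\end{enumerate}
\end{corollary}

The limit in part A has a positive third cumulant, so it is not Gaussian. The limits have the same shape as those found for the quadratic cost in \cite{FM}. For concave costs, however, the quadratic form does not come from a Taylor expansion of the cost function. It arises by averaging over the random cells.

\section{Conclusion}

We have determined the limit law and the asymptotic variance of the concave matching cost on the torus, for all $p\in(0,1)$ in dimension four and for $p\in(1/2,1)$ in dimension three. In both cases the centered cost is equivalent in mean square to a multiple of a truncated and centered squared $H^{-1}$ norm.

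Some questions remain. For $d=3$ and $p\le1/2$ we show only that \eqref{lim3} fails, and we do not identify the limit. We have no closed formula for $a$. The proof also uses translation invariance, so nonuniform densities and domains with boundary need further arguments.

\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{geom}}

\emph{Part (i).} The map $\xi\mapsto p|\xi|^{p-2}\xi$ is injective. Hence the level sets of $H_{yz}$ are smooth hypersurfaces away from the sites, and the faces stay away from the sites.

We claim that level sets of $H_{yz}$ and $H_{yz'}$ containing faces intersect in a set of zero area. If $y,z,z'$ are lifts of one point, these sets are distinct hyperplanes. Otherwise the three sites span a plane. If the two normals are parallel at $x$, then $x-y$, $x-z$ and $x-z'$ are linearly dependent, so $x$ lies in that plane. Off the plane the intersection is therefore transversal. The plane itself meets each level set in a set of zero area. This is clear for $d=4$, and for $d=3$ it holds because the normal at a point of the plane lies in the plane.

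The cell $V_y$ is defined by the inequalities $H_{yz}\le\psi_z-\psi_y$. The coarea formula gives $\kappa_{yz}$ as the derivative of its mass in the corresponding threshold. The claim and dominated convergence give continuity.

\medskip\noindent\emph{Part (ii).} Let $r(x)=|x-y|$ for $x\in V_y$. The Gauss--Green formula on the cells gives, in the sense of distributions,
\[
\Delta f_\psi=p(p+d-2)r^{p-2}\dd x-\nu .
\]
Test this with a smooth cutoff between $B(x',s)$ and $B(x',2s)$. By \eqref{sat},
\[
\nu(B(x',s))\lesssim s^{d-2+p}+\int_{B(x',2s)}\dist(\cdot,\cY)^{p-2}.
\]
For $t\le1$, the subset of $B(x',2s)$ where $\dist(\cdot,\cY)<t$ has volume at most $C\min\{s^d,N(B(x,20))t^d\}$. Integrating over levels proves the first bound.

For the second, scale so that $|\xi|=1$ and $|\xi'|=t\le1$, and let $\vartheta=|\xi-\xi'/t|$. Then
\[
\big||\xi|^{p-2}\xi-|\xi'|^{p-2}\xi'\big|^2=(t^{p-1}-1)^2+t^{p-1}\vartheta^2\ge(1-p)^2\big((1-t)^2+t\vartheta^2\big)=(1-p)^2|\xi-\xi'|^2 .
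\]

\medskip\noindent\emph{Part (iii).} Let $B=B(x,2)$ and let $u_B$ be the mean of $u$ on $B$. The function $u$ has bounded variation, and $|Du|=|u_y-u_z|\dd S$ on the faces. For almost every $x'\in B$,
\[
|u(x')-u_B|\lesssim\int_B|x'-\xi|^{1-d}\dd|Du|(\xi).
\]
By Cauchy--Schwarz,
\[
|u(x')-u_B|^2\lesssim\int_B\frac{\mathrm de_u(\xi)}{|x'-\xi|^{d-p/2}}\int_B\frac{\mathrm d\nu(\xi)}{|x'-\xi|^{d-2+p/2}} .
\]
The last integral is at most $Cw(x)$, by (ii) and a dyadic decomposition. Now integrate in $x'$.

\medskip\noindent\emph{Part (iv).} Fix $m$ in the simplex. The function $\psi\mapsto\int f_\psi\varrho-\sum m_j\psi_j$ is concave, has gradient $m(\psi)-m$, and tends to $-\infty$ at infinity modulo constants. A maximizer has positive masses, so it lies in $\Omega$. By (iii), $A$ is positive definite modulo constants. Since $\Omega$ is convex, the map is injective and has a $C^1$ inverse. Finally, a function $f$ satisfying the inequality in \eqref{sat} lies below $f_\psi$ for $\psi=f|_\cY$, with equality at the sites. This gives the last assertion. \qed

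\subsection{Proof of Proposition \ref{dirichlet}}

In this proof $V_j$ is the cell of $Y_j$ on the torus, and $\kappa_{jj'}$ is the total conductance between $V_j$ and $V_{j'}$.

Take an optimal matching that omits $Y_n$, and relabel so that it pairs $X_j$ with $Y_j$. Give the arc $j\to j'$, for $j<n$, the length
\[
\dist(X_j,Y_{j'})^p-\dist(X_j,Y_j)^p.
\]
Optimality excludes negative cycles. A matching that omits $Y_j$ differs from the chosen one by an alternating path and alternating cycles. Hence $\psi_j^*-\psi_n^*$ is the length of a shortest path from $j$ to $n$. The triangle inequality for these lengths says that $X_j\in V_j(\psi^*)$. If $j'$ is the parent of $j$ in a shortest-path tree, then also $X_j\in V_{j'}(\psi^*)$.

Thus there is a spanning tree on $\{1,\dots,n\}$ whose edges are labeled by the $n-1$ points $X_i$, such that each point lies on the face indexed by its edge.

Fix a labeled tree. The requirement $\psi_j+\dist(X_i,Y_j)^p=\psi_{j'}+\dist(X_i,Y_{j'})^p$ on each edge determines $\psi$ modulo constants. The differences of $\psi$ along the edges are unimodular linear coordinates, and each depends on a different $X_i$. By the coarea formula, the probability that this $\psi$ lies in $\mathrm d\psi$ and that every $X_i$ lies on its face is
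\[
n^{-(n-1)}\prod_{\text{edges }jj'}\kappa_{jj'}(\psi)\dd\psi .
\]
This vanishes off $\Omega$. Sum over trees and labelings and use the matrix-tree theorem. The law of $\psi^*$ is then bounded above by
\[
(n-1)!\,n^{-(n-1)}\det A^{\circ}(\psi)\,\mathbf 1_\Omega\dd\psi,
\]
where $A^\circ$ is $A$ with its last row and column removed. By Lemma \ref{geom}(i) and (iv), the image of this measure under $\psi\mapsto m(\psi)$ is the uniform probability on the simplex. Both measures have mass one, so they are equal. \qed

\subsection{Two auxiliary estimates}

The first estimate controls the randomness of both positions and masses by derivatives in the masses alone. It applies because a site of mass zero has no effect on the potential.

\begin{lemma}\label{poinc}
Let the $Y_j$ and $g_j$ be independent, with $g_j$ standard exponential. Let $F$ be a bounded function of them that is $C^1$ in $g$. Suppose that as $g_j\downarrow0$, $F$ has a limit that does not depend on $Y_j$. Then for $0\le\theta<1$ and $q\ge2$,
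\[
\E|F-\E F|^q\le C_{\theta,q}\,\E\Big(\sum_jg_j^\theta(\partial_{g_j}F)^2\Big)^{q/2}.
\]
\end{lemma}

\begin{proof}
For one pair $(Y,g)$, Cauchy--Schwarz gives
\[
(F(Y,g)-F(Y,0))^2\le C_\theta\, e^{g/2}\int_0^gs^\theta e^{-s/2}(\partial_sF)^2\dd s.
\]
Since $F(Y,0)$ is constant, taking expectations yields $\Var F\le C_\theta\E[g^\theta(\partial_gF)^2]$. The Efron--Stein inequality gives the case $q=2$ for several pairs.

For general $q$, apply this case to $(F-\operatorname{med}F)_\pm^{q/2}$. These variables vanish with probability at least $1/2$, so their second moments are at most twice their variances. H\"older's inequality completes the proof.
\end{proof}

By the uniqueness in Lemma \ref{geom}(iv) and the Arzel\`a--Ascoli theorem, $f$ converges to the potential without $Y_j$ as $m_j\to0$. The limit condition of Lemma \ref{poinc} therefore holds in all our applications.

Let $\cA$ be the event that $N(B(x,20))\le\log L$ and $N(B(x,2\log L))\le C_0(\log L)^d$ for all $x$. For a suitable $C_0$, binomial tail bounds give $\P(\cA^c)=O(L^{-D})$ for every $D$. We always have $W\lesssim n$. On $\cA$,
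\begin{equation}\label{Wsmall}
W\lesssim(\log L)^{(2-p)/d},\qquad\text{so that}\quad W^2(\log\log L)^2=o(\log L)\ \text{ if }d=4 .
\end{equation}

Let $u^\flat$ be $\tilde u$ mollified at scale $\log L$. On $\cA$, the averages of $w$ at that scale are bounded. Hence \eqref{coer} and Cauchy--Schwarz give
\begin{equation}\label{coarse}
\|\nabla u^\flat\|_2^2\lesssim\cE(u),\qquad\|u-u^\flat\|_2^2\lesssim(\log L)^3\cE(u)\qquad\text{on }\cA.
\end{equation}
Let $P_\Lambda$ be the projection onto the span of the $\varphi_k$ with $\lambda_k>\Lambda$. It follows from \eqref{coer} and \eqref{coarse} that
\begin{equation}\label{freq}
\|P_\Lambda u\|_2^2\lesssim W(\Lambda^{-1}+1)\cE(u),\qquad\|P_\Lambda u\|_2^2\lesssim\big(\Lambda^{-1}+(\log L)^3\big)\cE(u)\quad\text{on }\cA.
\end{equation}

\begin{lemma}\label{green}
\begin{enumerate}
\item[(a)] Up to a constant, $u=G(\eta-1/n)$ is a sum of $O(\log L)$ functions $v$ with $\cE(v)\lesssim W^C$ and $\|v\|_2\lesssim W^CL^\alpha$. If $d=3$, they also satisfy $\|v\|_2\,\cE(v)^{1/2}\lesssim W^C$.
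\item[(b)] We have $\|\tilde u^y\|_2\lesssim\sigma(1+|\log m_y|)$ on $\cA$, and $\|\tilde u^y\|_2\lesssim L^C(1+|\log m_y|)$ always.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $v$ is supported on a set of volume $s\le n/2$. Write $v=(v-\tilde v)+(\tilde v-\av v)+\av v$ on that set. The last term has norm at most $\|v\|_2/2$. By \eqref{coer} and the Sobolev inequality,
\begin{equation}\label{FK}
\|v\|_2^2\lesssim W(1+s^{2/d})\cE(v).
\end{equation}
On $\cA$, \eqref{coarse} gives in the same way $\|v\|_2^2\lesssim L^2\cE(v)$.

In both parts of the lemma, the function $u$ in question solves $Au=\varpi-m/n$ for a probability vector $\varpi$. Shift $u$ so that its median is zero. For $v=\Phi(u)$ with $\Phi$ nondecreasing and $1$-Lipschitz, we have $\cE(v)\le\cE(u,v)$.

For the negative part this gives $\cE(u_-)\le\av{u_-}\le n^{-1/2}\|u_-\|_2$. By \eqref{FK},
\[
\|u_-\|_2\lesssim WL^\alpha,\qquad\cE(u_-)\lesssim WL^{2-d},
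\]
and on $\cA$ the factors $W$ can be dropped.

For $t>0$, consider the layer $v_t=\min\{(u-t)_+,t\}$. It satisfies $\cE(v_t)\le t$ and $\av{v_t}\le t/2$. Where $v_t=t$, one of $|v_t-\tilde v_t|$ and $|\tilde v_t-\av{v_t}|$ is at least $t/4$. Chebyshev's and Sobolev's inequalities, with \eqref{coer} or \eqref{coarse}, therefore give
\begin{equation}\label{level}
|\{u>t\}|\lesssim\Big(\frac Wt\Big)^{\frac d{d-2}}+\frac Wt,\qquad|\{u>t\}|\lesssim t^{-\frac d{d-2}}+\frac{(\log L)^3}t\quad\text{on }\cA.
\end{equation}
Also $\|v_t\|_2^2\le t^2|\{u>t\}|$.

\emph{Part (a).} Let $t_0=L^{2-d}$, and let $t_1$ be the number of the form $2^jt_0$ in $[1,2)$. Decompose $u$ into $-u_-$, the function $\min(u_+,t_0)$, the layers $v_t$ with $t=2^jt_0<t_1$, and $v=(u-t_1)_+$. The function $\min(u_+,t_0)$ has energy at most $t_0$ and norm at most $L^\alpha$. The layers satisfy the required bounds by \eqref{level}. The last piece has support of volume $O(W^3)$, and $\cE(v)\le\int\eta v\lesssim\|v\|_2$. So \eqref{FK} bounds its norm and energy by $CW^C$.

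\emph{Part (b).} Work on $\cA$, and let $t_*=(\log L)^{-3}$. By the second bound in \eqref{level},
\[
\|\min(u_+,t_*)\|_2^2\lesssim nt_0^2+\int_{t_0}^{t_*}t\,|\{u>t\}|\dd t\lesssim\sigma^2 .
\]
There are $O(\log\log L)$ dyadic layers between $t_*$ and $W$. Each has norm $O(W)$ if $d=4$, and $O((\log L)^C)$ if $d=3$.

For $t\ge W$, we have $\|\tilde v_t\|_2\lesssim\int v_t\le t|\{u>t\}|\lesssim W$. By the maximum principle, $u^y$ is largest at $y$. A nonzero layer therefore has $m_y\le|\{u>t\}|\lesssim W/t$, so there are $O(1+|\log m_y|)$ such layers.

Summing and using \eqref{Wsmall} proves the bound on $\cA$, since subtracting the mean can only decrease the norm. The first bound in \eqref{level} gives the general estimate in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

We write $Z\prec b$ if, for all $\varepsilon,D>0$, we have $\P(|Z|>L^\varepsilon b)\le L^{-D}$ for large $L$, uniformly in deterministic parameters. For example, $W\prec1$. Let $r_{\max}$ be the largest cell radius. The proof has four steps.

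\medskip\noindent\emph{Step 1: bounds that lose a small power of $L$.} We show that
\begin{equation}\label{holder}
f(x)-f(x')\prec(1+|x-x'|)^\alpha,\qquad r_{\max}\prec1 .
\end{equation}
Let $F=\tilde f(0)$ and $u=G(\eta-1/n)$. By Lemma \ref{geom}, an infinitesimal variation $\delta m$ of the masses changes $F$ by $-\sum_ju_j\delta m_j$.

Consider a deterministic family of disjoint \emph{blocks} $B\subset\T$, each of volume at least $L^c$ for some fixed $c>0$. Let $\cG$ record which sites lie in each block, the total mass $M_B$ of each block, and the positions and masses of all other sites. Put
\[
\Xi=\sum_B\min_{t\in\R}\sum_{Y_j\in B}m_j(u_j-t)^2 .
\]
We claim that, for deterministic $b\ge1$,
\begin{equation}\label{block}
\Xi\prec b\quad\Longrightarrow\quad F-\E[F\mid\cG]\prec b^{1/2}.
\end{equation}

Outside a $\cG$-measurable event of probability $O(L^{-D})$, every block contains at least $L^c/2$ sites. Since $|F|\le L$, we may discard that event. Given $\cG$, the sites are independent and uniform in their blocks. Their masses can be written as $m_j=M_Bg'_j/S_B$, with new exponential variables $g'_j$ and $S_B=\sum_{Y_j\in B}g_j'$. Then
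\[
\partial_{g'_j}F=-\frac{M_B}{S_B}(u_j-u_B),
\]
where $u_B$ is the mass-weighted mean of $u$ over the sites in $B$. Hence
\[
\sum_j(g'_j)^\theta(\partial_{g'_j}F)^2\le\Xi\cdot\max_B\frac{M_B}{S_B}\cdot\max_j(g'_j)^{\theta-1}.
\]
Fix a large $q'$. The beta and gamma laws show that $M_B/S_B$ has bounded $q'$th moment for large $L$. So does $(g_j')^{\theta-1}$ if $\theta$ is close to $1$. Both maxima therefore have $L^{q'}$ norm $O(n^{1/q'})$. Also $\Xi\le\|u\|_2^2\le L^C$. Lemma \ref{poinc} and H\"older's inequality bound every $L^q$ norm of $F-\E[F\mid\cG]$ by $CL^\varepsilon b^{1/2}$. This proves \eqref{block}.

If $d=4$, take the single block $\T$. Lemma \ref{green}(a) gives $\Xi\prec1$, and $\E F=0$ by stationarity. A union bound over a net and \eqref{sat} give $\sup|f|\prec1$, and then \eqref{holder}.

Now let $d=3$. Let $L^c\le R\le L$, and suppose that
\begin{equation}\label{hyp}
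\P(r_{\max}>R)=O(L^{-D})\quad\text{for every }D.
\end{equation}
For $1\le r\le R$, we factor the translation of $\R/L\Z$ by $r$ into maps that preserve blocks. Let $s_j=2^{j-J}L$ for $0\le j\le J$, where $J$ is chosen so that $R\le s_0<2R$. Let $I_j=\bigcup_i[is_j,is_j+r)$, and define three kinds of maps.
\begin{itemize}
\item The map $\mathsf t_j$ translates $I_j$ by $s_j$ and fixes all other points. In particular $\mathsf t_J$ is the identity.
\item The map $\mathsf s_0$ rotates each interval $[is_0,(i+1)s_0)$ cyclically by $r$.
\item For $j\ge1$, the map $\mathsf s_j$ exchanges the two intervals of $I_{j-1}$ inside each $[is_j,(i+1)s_j)$ and fixes all other points.
\end{itemize}
Translation by $r$ equals $\mathsf t_0\mathsf s_0$, and $\mathsf t_{j-1}=\mathsf t_j\mathsf s_j$. Hence translation by $r$ equals $\mathsf s_J\cdots\mathsf s_0$.

Let these maps act on the first coordinate of the sites, leaving the masses unchanged. For $\mathsf s_0$, take as blocks the cubes $Q$ of the grid of mesh $s_0$. For $\mathsf s_j$ with $j\ge1$, take the sets $Q\cap\{x_1\in I_{j-1}\}$, with $Q$ in the grid of mesh $s_j$. All blocks have volume at least $R^2$. Each $\mathsf s_j$ preserves its blocks and the conditional law given the corresponding $\cG$.

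On $\{r_{\max}\le R\}$, the cells of the sites in a block $B\subset Q$ lie in a set $B^+$ consisting of at most two slabs of thickness $4R$ in the tripled cube $3Q$. Let $v$ be one of the pieces in Lemma \ref{green}(a), and let $t$ be the mean of $\tilde v$ on $3Q$. The trace and Poincar\'e inequalities on $3Q$ give
\[
\int_{B^+}(v-t)^2\lesssim\int_{3Q}(v-\tilde v)^2+R\,\|\tilde v-t\|_{L^2(3Q)}\|\nabla\tilde v\|_{L^2(3Q)} .
\]
By \eqref{coer}, the sum over $Q$ is at most a constant times
\[
W\cE(v)+R\|v\|_2(W\cE(v))^{1/2}\prec R.
\]
There are $O(\log L)$ pieces, so $\Xi\prec R$. By \eqref{block}, $F\circ\mathsf s_j-F\prec R^{1/2}$.

Telescope over the $O(\log L)$ maps, each of which preserves the law of the configuration. This gives $\tilde f(-r,0,0)-\tilde f(0)\prec R^{1/2}$. The same holds in each coordinate direction and at each base point. A union bound over a net and \eqref{sat} yield
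\[
\sup_{|x-x'|\le R}|f(x)-f(x')|\prec R^{1/2},\qquad r_{\max}\prec R^{1/(2p)} .
\]
Since $p>1/2$, hypothesis \eqref{hyp} passes from $R$ to $R^\beta$ for any fixed $\beta\in(1/(2p),1)$. It holds for $R=L$, so by iteration it holds for $R=L^c$ for every $c>0$. Taking $R=\max(L^c,\dist(x,x'))$ proves \eqref{holder}.

\medskip\noindent\emph{Step 2: a deterministic comparison.} Write $B_\ell=B(0,\ell)$. Consider two configurations with potentials $f$ and $f'$ and the same sites in $B_\ell$. Let $\Lambda\ge2$, and suppose that:
\begin{itemize}
\item in both, cells meeting $B_\ell$ have radius at most $\Lambda$, and $N(B(x,20))\le\Lambda$ on $B_\ell$;
\item both potentials have increments at most $\Lambda(1+|x-x'|)^\gamma$ on $B_\ell$;
\item for each site in $B_\ell$, its two cell volumes are positive and differ by at most $\ell^{-2}$.
\end{itemize}
We claim that there is $C$ such that, if $\ell\ge\Lambda^C$, then
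\begin{equation}\label{cacc}
\ell^{-d}\int_{B_{\ell/4}}\osc_{f'-f}\le\Lambda^C\ell^{-1/2}.
\end{equation}

Interpolate linearly between the restrictions $\psi,\psi'$ of the potentials to the sites in $B_\ell$. The interpolants $\psi_t$ satisfy the inequalities defining $\Omega$. Form their cells within $B_{3\ell/4}$, using these sites only. If $x$ is in the cell of $y$, comparison with a site within distance $\Lambda$ of $x$ gives
\[
|x-y|^p\le\Lambda^p+\Lambda(1+\Lambda+|x-y|)^\gamma .
\]
As $\gamma<p$, it follows that $|x-y|\le\Lambda^C$. For $t=0,1$, the cells of the sites in $B_{\ell/2}$ are the original cells.

Let $\bar\kappa=\int_0^1\kappa(\psi_t)\dd t$, with Laplacian $\bar A$. Let $v=\psi'-\psi-(f'-f)(0)$, so that $|v|\le\Lambda^C\ell^\gamma$. Lemma \ref{geom}(i) and (ii) give, for $y\in B_{\ell/2}$,
\[
|(\bar Av)_y|\le\ell^{-2},\qquad\sum_z\bar\kappa_{yz}|y-z|^2\le\Lambda^C .
\]
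Choose a cutoff $\zeta$ supported in $B_{\ell/2}$, equal to $1$ on $B_{\ell/3}$, with $|\nabla\zeta|\lesssim1/\ell$. Testing with $\zeta^2v$ gives
\[
\tfrac12\sum_{y,z}\bar\kappa_{yz}(\zeta_yv_y-\zeta_zv_z)^2=\sum_y\zeta_y^2v_y(\bar Av)_y+\tfrac12\sum_{y,z}\bar\kappa_{yz}v_yv_z(\zeta_y-\zeta_z)^2\le\Lambda^C\ell^{d+2\gamma-2}.
\]
Almost everywhere, $\partial_tf_{\psi_t}$ equals $v$ on the cells at time $t$, up to a constant. Apply Lemma \ref{geom}(iii) at each $t$ and integrate. Since $\gamma<3/4$, this proves \eqref{cacc}.

\medskip\noindent\emph{Step 3: proof of (a).} Compare two tori with sides $L\le L'\le2L$, and take $\ell=L^{1/4}$. Their numbers of sites in $B_\ell$ are binomial with the same mean. By Poisson approximation, the sites in $B_\ell$ and their variables $g_j$ can be coupled to agree outside an event of probability $O(\ell^{2d}/n)=O(L^{-d/2})$. The corresponding masses then differ by $\prec L^{-d/2}$.

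By Step 1, the hypotheses of Step 2 hold with $\Lambda=L^\varepsilon$ outside an event of probability $O(L^{-1})$. For small $\varepsilon$, \eqref{cacc} bounds the average of $|\nabla(\tilde f'-\tilde f)|^2$ on $B_{\ell/4}$ by $L^{-1/9}$.

Let $\delta=L^{-1/100}$ and $|x|\le1/\delta$. Average the increment over base points in $B_{\ell/8}$, and use stationarity and Chebyshev's inequality. For every $t>0$ and large $L$,
\begin{equation}\label{chain}
\P\big(|\tilde f'(x)-\tilde f'(0)|>t+\delta\big)\le\P\big(|\tilde f(x)-\tilde f(0)|>t\big)+\delta .
\end{equation}

Fix $q\ge1$, let $|x|$ be large, and put $L_0=|x|^{100q}$. For $L\le2L_0$, we have
\[
\P\big(|\tilde f(x)-\tilde f(0)|>|x|^\gamma/2\big)\lesssim|x|^{-q}.
\]
Indeed, the event is empty if $L<|x|^\gamma/2$. Otherwise $L$ lies between two fixed powers of $|x|$, and \eqref{holder} applies because $\gamma>\alpha$.

For larger $L$, start from a torus of side between $L_0$ and $2L_0$ and apply \eqref{chain} along successive doublings, with a possibly shorter last step. The errors $\delta$ sum to $O(|x|^{-q})$. Since $|f-\tilde f|\le1$, part (a) follows.

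We record two consequences. Let $\mathcal B(s,t)$ be the event that some site $y$ and some $x\in V_y$ satisfy $|x-y|\ge t$ and $\min(|x|,|y|)\le s$. Round $x$ and $y$ to lattice points and use \eqref{sat} and $\gamma<p$. A union bound gives, for all $q$ and all $t\ge1$,
\begin{equation}\label{radii}
\P(\mathcal B(s,t))\le C_q(1+s)^dt^{-q}.
\end{equation}
Next, define
\[
M(x)=\sum_{y,z}\eta(x-y)\kappa_{yz}\big(|y-z|^2+|y-z|^4\big).
\]
Outside $\mathcal B(t+1,t)$, Lemma \ref{geom}(ii) gives $M(0)\lesssim t^6\nu(B_{t+1})\lesssim t^6(t^d+N(B_{Ct}))$. Hence
\begin{equation}\label{Mmom}
\sup_n\E M(0)^q<\infty\quad\text{for every }q.
\end{equation}

\medskip\noindent\emph{Step 4: proof of (b).} The marked sites converge locally to $\omega$, and $f-f(0)$ is tight by \eqref{sat}. In any subsequential limit, the potential modulo constants is jointly stationary with $\omega$ and satisfies the tail bound (a). By \eqref{radii}, its cells are bounded and locally finite in number, and their volumes are the marks.

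Take any two potentials with these properties, and couple them conditionally independently given $\omega$. The coupling is stationary. By union bounds, the hypotheses of Step 2 hold with $\Lambda=\ell^\varepsilon$, with probability tending to one as $\ell\to\infty$. The field $\osc_{f'-f}$ is stationary and bounded, so \eqref{cacc} forces it to vanish. Thus $f'-f$ is constant.

This proves that the limit is unique and is a function of $\omega$. The properties used are preserved by isometries, so this function commutes with them. \qed

\subsection{Proof of Proposition \ref{homog}}

For a function $v$ on the sites, define its current and its energy density by
\[
J_v(x)=\tfrac12\sum_{y,z}\eta(x-y)\kappa_{yz}(v_z-v_y)(z-y),\qquad D_v(x)=\tfrac12\sum_{y,z}\eta(x-y)\kappa_{yz}(v_z-v_y)^2 .
\]
Then $|J_v|^2\le D_vM$, and on the torus $\int_\T D_v=\cE(v)$. We again proceed in four steps.

\medskip\noindent\emph{Step 1: the constant $a$.} Consider the limiting network of Proposition \ref{local}. By Lemma \ref{geom}(i), its conductances are the limits of those on the torus. Each site has finitely many neighbors, and \eqref{Mmom} holds by Fatou's lemma. The network is connected by Lemma \ref{geom}(iii).

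Call a random function $\Theta$ on the sites, defined modulo constants, \emph{admissible} if it is jointly stationary with $\omega$, satisfies $A\Theta=0$, and has $\E D_\Theta(0)+\E|\nabla\tilde\Theta(0)|<\infty$. We show that there is $a\in\R$ with
\begin{equation}\label{ohm}
\E J_\Theta(0)=a\,\E\nabla\tilde\Theta(0)\qquad\text{for every admissible }\Theta.
\end{equation}

Given $\omega$, the increments of $\Theta$ have finite second moments, because the energy is finite and the network is connected. Replacing the increments by their conditional expectations preserves admissibility and both sides of \eqref{ohm}. So we may assume that $\Theta$ is a function of $\omega$.

Suppose that $\E\nabla\tilde\Theta(0)=0$. The Poisson process is mixing. The mean ergodic theorem along lines therefore gives $(\tilde\Theta(sx)-\tilde\Theta(0))/s\to0$ in $L^1$ as $s\to\infty$, for each $x$.

Fix $\delta>0$, and let $v$ be $\Theta-\tilde\Theta(0)$ truncated at $\pm\delta s$. Let $\zeta\geq0$ equal $1$ on $B_{s+1}$, vanish outside $B_{3s}$, and satisfy $|\nabla\zeta|\lesssim1/s$. Testing $A\Theta=0$ with $\zeta v$ gives
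\[
\sum_{y,z}\kappa_{yz}\zeta_y(\Theta_y-\Theta_z)(v_y-v_z)\lesssim\delta\sum_{y\in B_{3s}}\sum_z\kappa_{yz}|\Theta_y-\Theta_z||y-z| .
\]
The right side has expectation $O(\delta s^d)$. All terms on the left are nonnegative. For fixed $x$, the probability that the truncation affects an edge contributing to $D_\Theta(sx)$ tends to zero. As $D_\Theta$ is stationary and integrable, the left side has expectation at least $|B_s|(\E D_\Theta(0)-o(1))$. Letting $s\to\infty$ and then $\delta\to0$ shows that $D_\Theta=0$, and hence $J_\Theta=0$.

The pairs $(\E\nabla\tilde\Theta(0),\E J_\Theta(0))$ therefore form the graph of a linear map on a subspace of $\R^d$. By Proposition \ref{local}(b), the graph is invariant under the orthogonal group. The subspace is thus $\{0\}$ or $\R^d$, and the map is scalar. This proves \eqref{ohm}.

\medskip\noindent\emph{Step 2: transfer to the torus.} Let $v$ be a random periodic function on the sites, and let $b$ be a deterministic function on $\T$, both depending on $n$. Suppose that $\E\cE(v)\lesssim n$, that $|(Av)_y|\le\varepsilon_nm_y$ with $\varepsilon_n\to0$, that $|b|\lesssim1$, and that $\sup|\nabla b|\to0$. We claim that
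\begin{equation}\label{flux}
\E\av{b\,(J_v-a\nabla\tilde v)}\to0 .
\end{equation}

Choose $\xi$ uniformly on $\T$, independently of everything else. Translate the configuration by $-\xi$, and attach the value $b(\xi)(v_y-\tilde v(\xi))$ to each site $y$. Local energies are tight. Lemma \ref{geom}(iii), the bound \eqref{radii}, and the positivity of the limiting marks show that these values are locally tight as well.

Take a subsequential limit $\Theta$, jointly with the network. It is stationary, because $\xi$ is uniform and $b$ varies slowly. It is harmonic, because $\varepsilon_n\to0$ and the conductances converge. Fatou's lemma and \eqref{coer} show that it is admissible.

The variables $J_v(\xi)$ and $\nabla\tilde v(\xi)$ are bounded in $L^{3/2}$. This follows from $|J_v|^2\le D_vM$, \eqref{Mmom}, \eqref{coer} and H\"older's inequality. Their expectations against $b(\xi)$ therefore pass to the limit, and \eqref{ohm} gives \eqref{flux}.

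\medskip\noindent\emph{Step 3: spectral measures.} Let $\mu_i$ be the positive eigenvalues of the problem $(A\chi)_y=\mu m_y\chi_y$, with eigenfunctions $\chi_i$ orthonormal in $L^2(\T)$. Then $G\chi_i=\chi_i/\mu_i$, and $G$ vanishes on the orthogonal complement of the $\chi_i$. Define a probability measure $\pi_k$ on $[0,\infty]$ by placing mass $(\varphi_k,\chi_i)^2/n$ at $\mu_i/\lambda_k$ and the remaining mass at $\infty$. We show that $a>0$ and that
\begin{equation}\label{spec}
\E\pi_k\to\delta_a\quad\text{weakly, uniformly in }k\in\cK.
\end{equation}

Take any sequence $k\in\cK$, and write $\varphi=\varphi_k$ and $s=\lambda_k^{-1/2}\to\infty$. Fix $\tau>0$, and let $u$ solve
\[
\tau m_yu_y+s^2(Au)_y=\tau\int_{V_y}\varphi .
\]
Then $\av{u\varphi}=\int\tau/(\tau+t)\dd\pi_k(t)$. The maximum principle gives $|u|\le\sqrt2$, and testing with $u$ gives $s^2\cE(u)\le\tau n$. So $v=su$ satisfies the hypotheses of Step 2.

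Test the equation with $\varphi|_\cY$. By \eqref{radii}, replacing $\varphi(y)$ by $\varphi(x)$ for $x\in V_y$ produces an expected error $O(n/s)$. By Taylor's formula and \eqref{Mmom}, $\cE(v,s\varphi|_\cY)$ equals $\int J_v\cdot s\nabla\varphi$ up to an error of the same expected size. Thus
\[
\tau\E\av{u\varphi}+\E\av{J_v\cdot s\nabla\varphi}\to\tau .
\]
Apply \eqref{flux} to each component of $b=s\nabla\varphi$, and note that
\[
\av{\nabla\tilde v\cdot s\nabla\varphi}=\av{\tilde u\varphi}=\av{u\varphi}+o(1).
\]
We obtain $(\tau+a)\E\av{u\varphi}\to\tau$. Since $0\le\av{u\varphi}\le1$, this forces $a\ge0$. It also shows that $a$ is uniquely determined by \eqref{ohm}. Convergence of these transforms for every $\tau>0$ gives \eqref{spec}.

On $\cA$, the second bound in \eqref{freq} gives
\[
\cE(G\varphi)=(\varphi,G\varphi)\le\sqrt n\,\|P_{\lambda_k/2}G\varphi\|_2\lesssim s\sqrt{n\,\cE(G\varphi)} .
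\]
Hence $\int t^{-1}\dd\pi_k=(\varphi,G\varphi)/(ns^2)\lesssim1$ on $\cA$. This excludes $a=0$.

\medskip\noindent\emph{Step 4: summation.} By \eqref{freq}, $\|G\|_{\mathrm{HS}}\le L^C$ always, so we may work on $\cA$.

On the span of the $\chi_i$ with $\mu_i\le\mu$, we have $\cE(u)\le\mu\|u\|_2^2$. By \eqref{freq}, $I-P_{C\mu}$ is injective on this span if $\mu\le c(\log L)^{-3}$. Likewise, $I-P_{CW\mu}$ is injective if $\mu\le c/W$. Counting Fourier modes, and recalling that there are fewer than $n$ eigenvalues, we find that $\min_i\mu_i\gtrsim L^{-2}$ and
\[
\#\{i:\mu_i\le\mu\}\lesssim
\begin{cases}n\mu^{d/2}&\text{if }\mu\le c(\log L)^{-3},\\ n\min\{(W\mu)^{d/2},1\}&\text{for all }\mu.\end{cases}
\]
Fix $K>1/a$, and put $\mu_*=(\log L)^{-4}/K$. Summing dyadically and using \eqref{Wsmall} gives
\begin{equation}\label{trace}
\sum_{\mu_i\le\mu_*}\mu_i^{-2}\lesssim n\sigma^2,\qquad\sum_{\mu_i>\mu_*}\mu_i^{-2}=o(n\sigma^2),
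\end{equation}
where the implied constant in the first bound does not depend on $K$.

Now expand in the Fourier basis:
\[
\|G-\Gamma\|_{\mathrm{HS}}^2=\sum_{k\ne0}\int\Big(\frac1{\lambda_kt}-\beta_k\Big)^2\dd\pi_k(t).
\]
For $k\in\cK$ and $t\ge1/K$, the integrand is $\lambda_k^{-2}$ times a bounded continuous function of $t$ that vanishes at $a$. By \eqref{spec}, these terms have total expectation $o(n\sigma^2)$.

In all remaining terms the integrand is at most $(\lambda_kt)^{-2}$. They sum to at most
\[
\sum_i\mu_i^{-2}\,\big\|P_{K\min(\mu_i,\mu_*)}\chi_i\big\|_2^2 .
\]
For $\mu_i\le\mu_*$, \eqref{freq} bounds the squared norm by $C/K+o(1)$. By \eqref{trace}, the sum is at most $(C/K+o(1))n\sigma^2$. Letting $n\to\infty$ and then $K\to\infty$ completes the proof. \qed

\subsection{Proof of Theorem \ref{main}}

Write
\[
\mathsf m=\sum_jm_j\delta_{Y_j},\qquad\mathsf Y=\sum_j\delta_{Y_j},\qquad\mathsf X=\sum_{i<n}\delta_{X_i},\qquad v_n=\frac1n\sum_k\beta_k^2\asymp\sigma^2 .
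\]
For each $y$ we have $\|\Gamma\delta_y\|_2^2=v_n$ and $\|\nabla\Gamma\delta_y\|_2^2\lesssim1$. We first approximate the semi-discrete potential, then the matching potential, and finally the cost.

\medskip\noindent\emph{Step 1: the semi-discrete potential.} Let $\Psi=f+\Gamma\mathsf m$. We show that
\begin{equation}\label{linear}
\E\av{\Psi^2}=o(\sigma^2).
\end{equation}
Since $\E\av{(\Psi-\tilde\Psi)^2}=O(1)$, it suffices to treat $\tilde\Psi$. By stationarity, $\E\tilde\Psi(x)=0$. Lemma \ref{geom} gives
\[
\partial_{g_j}\Psi=-\frac n{\sum_ig_i}\Big(u^{Y_j}-\Gamma\delta_{Y_j}+\frac1n\Gamma\mathsf m\Big).
\]
The prefactor is independent of $(Y,m)$ and has bounded second moment. Apply Lemma \ref{poinc} with $q=2$ and $\theta=0$ at each $x$, and integrate:
\[
\E\|\tilde\Psi\|_2^2\lesssim\E\sum_j\big\|\eta*(u^{Y_j}-\Gamma\delta_{Y_j})\big\|_2^2+\sigma^2 .
\]

Call a site \emph{good} if its mass is at least $\delta$ and its cell has radius at most $1/\delta$. For a good site $y$ and $x\in V_y$, we have $\|\Gamma\delta_y-\Gamma\delta_x\|_2\lesssim1/\delta$. Averaging over $x\in V_y$ bounds the contribution of the good sites by a constant times
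\[
\delta^{-1}\E\|G-\Gamma\|_{\mathrm{HS}}^2+n\delta^{-3}.
\]
For fixed $\delta$, this is $o(n\sigma^2)$ by Proposition \ref{homog}.

By Lemma \ref{green}(b) and Cauchy--Schwarz, the other sites contribute at most
\[
Cn\sigma^2\,\P(Y_1\text{ is not good})^{1/2}+o(1).
\]
This probability tends to zero with $\delta$, uniformly in $n$. Indeed, $\P(m_1<\delta)\le\delta$, and by stationarity the radius condition fails with probability at most $C\E[N(B_1);\mathcal B(1,1/\delta)]$, which is controlled by \eqref{radii}. This proves \eqref{linear}.

\medskip\noindent\emph{Step 2: the matching potential.} We show that
\begin{equation}\label{transfer}
\E\av{(f^*+\Gamma\mathsf Y-\Gamma\mathsf X)^2}=o(\sigma^2)
\end{equation}
by expanding the square. By Proposition \ref{dirichlet}, $f^*+\Gamma\mathsf Y$ has the law of $\Psi-\Gamma(\mathsf m-\mathsf Y)$. Since $\Var m_1\to1$, \eqref{linear} gives
\[
\E\av{(f^*+\Gamma\mathsf Y)^2}=v_n+o(\sigma^2).
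\]
Direct computation gives $\E\av{(\Gamma\mathsf X)^2}=(1-1/n)v_n$ and $\E\av{\Gamma\mathsf X\cdot\Gamma\mathsf Y}=0$.

For the remaining term, apply Proposition \ref{dirichlet} with $\varrho=1+t\varphi_k$. For small $t$,
\[
\E\Big[(f^*,\varphi_k)\prod_{i<n}(1+t\varphi_k(X_i))\Big]=\E(f_t,\varphi_k),
\]
where $f_t$ is the semi-discrete potential for this density. Differentiating the mass equation at $t=0$ gives $\partial_tf_t=G\varphi_k$ modulo constants. By \eqref{freq}, the derivative of $(f_t,\varphi_k)$ is bounded by $L^C$, uniformly for small $t$. We may therefore differentiate under the expectation, and
\[
\E\Big[(f^*,\varphi_k)\sum_{i<n}\varphi_k(X_i)\Big]=\E(\varphi_k,G\varphi_k).
\]
Multiply by $\beta_k/n^2$ and sum over $k$. Proposition \ref{homog} yields
\[
\E\av{f^*\,\Gamma\mathsf X}=n^{-1}\E\operatorname{tr}(\Gamma G)=v_n+o(\sigma^2).
\]
The leading terms $v_n-2v_n+v_n$ cancel, which proves \eqref{transfer}.

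\medskip\noindent\emph{Step 3: the cost.} Fix all points except $X_n=x$. Up to terms independent of $x$, we have $\cM_n=f^*(x)$ and $Q_n=\Gamma(\mathsf X-\mathsf Y)(x)$. For the second identity, note that $\sum_k\beta_k\varphi_k(x)^2$ is constant.

Both $\cM_n$ and $Q_n$ are invariant under permuting either sample and under exchanging the samples. The Efron--Stein inequality and \eqref{transfer} therefore give
\[
\Var(\cM_n-Q_n)\le2n\,\E\av{(f^*+\Gamma\mathsf Y-\Gamma\mathsf X)^2}=o(n\sigma^2).\qquad\qed
\]

\subsection{Proof of Corollary \ref{laws}}

Let $Z_i=(X_i,Y_i)$ and $\phi_k(x,y)=\varphi_k(x)-\varphi_k(y)$. The variables $\phi_k(Z_1)$ are centered and orthogonal, with variance $2$. With
\[
h_n(z,z')=\frac1n\sum_k\beta_k\phi_k(z)\phi_k(z'),
\]
we have
\[
Q_n=\sum_{i<j}h_n(Z_i,Z_j)+\frac12\sum_ih_n(Z_i,Z_i).
\]
The diagonal sum has variance $n^{-1}\sum_k\beta_k^2$. The first sum is a degenerate $U$-statistic with variance $2(1-1/n)\sum_k\beta_k^2$. By Theorem \ref{main}, $\Var\cM_n\sim2\sum_k\beta_k^2$. Moreover,
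\[
\sum_k\beta_k^2\sim\frac{L^4}{16\pi^4a^2}\sum_{k\in\Z^3\setminus\{0\}}|k|^{-4}\quad(d=3),\qquad\sum_k\beta_k^2\sim\frac{L^4\log L}{8\pi^2a^2}\quad(d=4).
\]
Since $T_n=\cM_n/(nL^p)$, this proves both variance formulas.

\medskip\noindent\emph{Part A.} By the same computation, the modes $|k|>K$ contribute at most $C/K$ to the variance of $Q_n/L^2$. For $|k|\le K$, the variables $(2n)^{-1/2}\sum_i\phi_k(Z_i)$ converge jointly to independent standard normal variables. Also $\beta_k/L^2=1/(4\pi^2a|k|^2)$. Letting $n\to\infty$ and then $K\to\infty$ identifies the limit of $(Q_n-\E Q_n)/L^2$. Theorem \ref{main} gives \eqref{lim3}.

\medskip\noindent\emph{Part B.} We use \cite[Theorem 1]{Hall}. Let $h_n$ be a symmetric kernel with $\E[h_n(Z_1,Z_2)\mid Z_1]=0$, and put $\bar h_n(z,z')=\E[h_n(Z_1,z)h_n(Z_1,z')]$. That theorem states that $\sum_{i<j}h_n(Z_i,Z_j)$ is asymptotically normal, with mean zero and variance $n^2\E h_n^2/2$, provided that
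\[
\frac{\E\bar h_n^2+n^{-1}\E h_n^4}{(\E h_n^2)^2}\to0,
\]
where all kernels are evaluated at $(Z_1,Z_2)$.

In our case $\E h_n^2=4n^{-2}\sum\beta_k^2\asymp n^{-1}\log L$ and $\E\bar h_n^2=16n^{-4}\sum\beta_k^4\asymp n^{-2}$. Also $\sup|h_n|\lesssim n^{-1}\sum\beta_k\lesssim1$, so $\E h_n^4\lesssim\E h_n^2$. The ratio is therefore $O(1/\log L)$. Theorem \ref{main} gives \eqref{lim4}.

\medskip\noindent\emph{Part C.} Changing one of the $2n$ points changes $T_n$ by at most $1/n$. The bounded differences inequality gives
\[
\P\big(\sqrt n\,|T_n-\E T_n|\ge t\big)\le2e^{-t^2}.
\]
For $p\le1/2$ we have $(p+1)/3\le1/2$, so any limit of the left side of \eqref{lim3} has sub-Gaussian tails. The right side is a positive multiple of a chi-squared variable plus an independent variable, and so it does not. \qed

\end{document}
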